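# The exact range of the Kesten–Stigum bound for asymmetric binary channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider broadcasting on a tree through a two-state channel with stationary law $(p,1-p)$ and second eigenvalue $\lambda>0$. We prove that the Kesten–Stigum bound is the exact reconstruction threshold on every tree if and only if $p(1-p)\ge 1/6$. For $p(1-p)>1/6$ we determine the information at the root, up to a constant factor, on every tree and with arbitrary edge parameters. We deduce the exact weak recovery threshold of the assortative block model with two unequal communities, at every degree, when $p(1-p)\ge1/6$. We also treat $\lambda<0$ for $1/3\le p\le 2/3$. Finally, we prove a criterion for non-tightness that applies to all reversible channels. The proofs use no computer assistance.

## 1. Introduction

Let $T$ be a locally finite tree with root $\rho$. Let $M$ be a Markov matrix on a finite set $\Omega$, with stationary law $\pi$. The root spin $\sigma_\rho$ has law $\pi$, and each child draws its spin independently from the row of $M$ indexed by its parent's spin.

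Let $\Delta_n$ be the largest total variation distance between the laws of the level-$n$ spins given two values of $\sigma_\rho$. It is nonincreasing in $n$. *Reconstruction* holds if $\Delta_n\not\to0$. On a Galton–Watson tree the tree is observed, and reconstruction means $\mathbb E\Delta_n\not\to0$. We count the $d$-ary tree as a Galton–Watson tree.

Reconstruction holds if $d|\lambda|^2>1$, where $d$ is the mean offspring number and $\lambda$ is the second eigenvalue of $M$ [KS]. The basic question is when this *Kesten–Stigum (KS) bound* is the true threshold. It has remained open even for two states.

Every irreducible two-state channel has the form
$$M(i,j)=\lambda\mathbf 1_{i=j}+(1-\lambda)\pi_j,\qquad \pi_+=p,\quad \pi_-=q=1-p. \tag{1}$$
We assume $0<p\le q$, so that $-p/q\le\lambda<1$. The case $\lambda>0$ includes all two-state substitution processes in continuous time, the ferromagnetic Ising model in a field, and the assortative block model. The case $\lambda=-p/q$ is the hard-core model.

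### Previous results

- For $p=1/2$ the bound is tight [BRZ, EKPS]. Pemantle and Peres [PP] gave an exact capacity criterion.
- The bound is not tight for sufficiently small $p$ (Mossel [M]). It is tight for sufficiently small asymmetry (Borgs, Chayes, Mossel and Roch [BCMR]).
- On $d$-ary trees, Liu and Ning [LN] proved non-tightness for $pq<1/6$. They proved tightness for $pq>1/6$ when $d$ exceeds an unspecified $D(p)$.
- The value $pq=1/6$, that is, $p_*=\frac12-\frac1{2\sqrt3}\approx0.2113$, appears in the large-degree analysis of [CLM]. Ricci-Tersenghi, Semerjian and Zdeborová [RSZ] predicted by the cavity method that it is the critical asymmetry for every degree distribution.
- For Potts channels the bound is not tight with five or more states [S]. It is tight at large degree with three or four states [S, MSS]. Two recent preprints [O1, O2] prove tightness on all regular and Poisson trees for three states and for four ferromagnetic states. By merging states, they give the isolated values $p=1/3$ and $p=1/4$ of (1) on those trees.
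- Liu, Jammalamadaka and Ning [LJN] proved non-tightness for a Kimura-type model with two classes of $k\ge4$ states.

### Results

The main theorem proves the prediction of [RSZ] for $\lambda>0$. It includes both boundary cases, $pq=1/6$ and $d\lambda^2=1$. Write $\operatorname{br}(T)$ for the branching number.

**Theorem 1.** *Consider the channel (1) with $0<\lambda<1$.*

*(a) Let $pq\ge1/6$. On every Galton–Watson tree with finite mean $d$, reconstruction holds if and only if $d\lambda^2>1$. On every infinite locally finite tree, it holds if $\operatorname{br}(T)\lambda^2>1$ and fails if $\operatorname{br}(T)\lambda^2<1$.*

*(b) Let $pq<1/6$. On every Galton–Watson tree with mean $d>1$ and finite third moment, reconstruction holds for some $\lambda$ with $d\lambda^2<1$.*

Part (a) is the main new result. For $d$-ary trees, part (b) is due to [LN].

Next, give each edge its own parameter $\lambda_e\in(0,1)$, keeping $p$ fixed. Let $\Lambda_v$ be the product of the $\lambda_e$ from $\rho$ to $v$. Give the edge $e$ entering $v$ the resistance $(1-\lambda_e^2)/\Lambda_v^2$, and let $R_n$ be the effective resistance from $\rho$ to level $n$. Put
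$$\xi(i)=\frac{\mathbf 1_{i=+}-p}{\sqrt{pq}},\qquad X_n=\operatorname{Var}\,\mathbb E[\xi(\sigma_\rho)\mid\text{level-}n\text{ spins}].$$

**Theorem 2.** *If $pq>1/6$, then for every tree, all edge parameters and all $n\ge1$,*
$$\frac1{1+R_n}\le X_n\le\frac{27}{(6pq-1)R_n}.$$
*In particular, reconstruction holds if and only if $\sup_nR_n<\infty$.*

For example, $X_n\asymp1/n$ on the $d$-ary tree when $d\lambda^2=1$.

**Theorem 3.** *Let $1/3\le p\le1/2$, $\lambda\ge-p/q$ and $|\lambda|<1$. On every Galton–Watson tree with finite mean $d$, reconstruction holds if and only if $d\lambda^2>1$.*

*For the hard-core model on the $d$-ary tree with $d=2,3,4$, reconstruction holds exactly when the fugacity exceeds $14+10\sqrt2$, $\ 9+\frac{21}4\sqrt3$ and $16$, respectively.*

In the associated block model, $n$ vertices get independent labels of law $\pi$. Vertices with labels $i,j$ are joined independently with probability $dM(i,j)/(n\pi_j)$. *Weak recovery* means finding, with high probability, a vertex set whose shares of the two communities differ by at least a positive constant.

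**Corollary 4.** *Suppose that $pq\ge1/6$ and $0<\lambda<1$, or that $p\ge1/3$ and $-p/q<\lambda<1$. Then weak recovery is possible if and only if $d\lambda^2>1$, and it is then possible in polynomial time.*

*Proof.* For block models with equal expected degrees, non-reconstruction on the Poisson$(d)$ tree implies that weak recovery is impossible. This reduction is due to [MNS] and is given in general form in [GP]. Apply Theorems 1(a) and 3. For $d\lambda^2>1$, Abbe and Sandon [AS] give an efficient algorithm for general block models. ∎

The last theorem explains Theorem 1(b) and the non-tightness results of [S, LJN] by one inequality.

**Theorem 5.** *Fix an offspring law with mean $d>1$ and finite third moment. Let $M$ be irreducible and reversible, and suppose the largest modulus $\lambda$ of its nontrivial eigenvalues satisfies $d\lambda^2=1$. Let $\xi_\ell$ be orthonormal eigenfunctions in $L^2(\pi)$ with eigenvalues in $\{\lambda,-\lambda\}$. Let $Q(i,j)=\sum_\ell c_\ell\xi_\ell(i)\xi_\ell(j)$ with $c_\ell\ge0$. If*
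$$\Phi(Q):=\sum_{i,j}\pi_i\pi_jQ(i,j)^3-2\sum_\ell c_\ell^3>0,$$
*then reconstruction holds for every channel sufficiently close to $M$. In particular, the KS bound is not tight.*

One consequence is that the KS bound is not tight for Felsenstein's F81 model of DNA evolution whenever the four base frequencies are not all equal.

### Method

For Theorems 1(a) and 2 we construct a measure of information $N$ that is subadditive at vertices and contracts by $\lambda^2$ along edges.

The $\chi^2$ information contracts by exactly $\lambda^2$, but it is not subadditive for asymmetric priors. The symmetrized Kullback–Leibler divergence, used by Formentin and Külske [FK], is additive but does not contract enough. We add to it a term measuring the asymmetry of the log-likelihood ratio. This term is a supremum over test functions with a third-derivative constraint, in the spirit of Zolotarev's ideal metrics. The constraint is preserved both by convolution and by the flow associated with an edge.

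## 2. The potential

An *experiment* $E=(a,b)$ is a pair of probability vectors on a finite set. They are the laws of an observation given spin $+$ and given spin $-$. Write $\Delta(E)$ for their total variation distance. Call $E$ *positive* if $a$ and $b$ have the same support. We discard outcomes of probability zero.

The experiment at the root of a finite tree is built by two operations:

- the product $E\otimes E'=(a\otimes a',\,b\otimes b')$;
- the passage through an edge, $E^\lambda=(\lambda a+(1-\lambda)c,\ \lambda b+(1-\lambda)c)$, where $c=pa+qb$.

We have $(E^\lambda)^\mu=E^{\lambda\mu}$ and $\Delta(E^\lambda)=|\lambda|\Delta(E)$. For $0<\lambda<1$, the experiment $E^\lambda$ is positive. Let $I$ be the experiment that reveals the spin.

In Sections 2–4 we assume $pq\ge1/6$ and write
$$\kappa=q-p,\qquad S=\sinh h,\qquad C=\cosh h,\qquad m=\tanh h.$$
Thus $\kappa\ge0$ and $1-3\kappa^2=2(6pq-1)\ge0$.

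To a positive experiment we attach the measure
$$\nu_E=\sum_\omega\sqrt{a_\omega b_\omega}\;\delta_{h_\omega},\qquad h_\omega=\tfrac12\log\frac{a_\omega}{b_\omega}.$$
Then $\nu_{E\otimes E'}=\nu_E*\nu_{E'}$, and
$$\int C\,d\nu_E=1,\qquad\int S\,d\nu_E=0,\qquad\int|S|\,d\nu_E=\Delta(E). \tag{2}$$
Let $J(E)=\int hS\,d\nu_E$. This is a quarter of the symmetrized Kullback–Leibler divergence. Since $C\,d\nu_E$ is a probability measure and $hS\ge Cm^2$, we have $J\ge\Delta^2$.

**Definition.** Let $\mathcal F$ be the set of smooth odd functions $\psi:\mathbb R\to\mathbb R$ with
$$-2\cosh h\le\psi'''(h)-\psi'(h)\le6\cosh h\qquad\text{for all }h. \tag{3}$$
For a positive experiment $E$, set
$$N(E)=J(E)+\kappa\sup_{\psi\in\mathcal F}\int\psi\,d\nu_E .$$

Integrating (3) from $0$ gives
$$-2S\le\psi''-\psi\le6S\qquad(h\ge0). \tag{4}$$

**Lemma 6.** $J\le N\le3J$.

*Proof.* The first inequality holds because $0\in\mathcal F$.

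For the second, let $\psi\in\mathcal F$. Subtracting a multiple of $S$ changes neither (3) nor $\int\psi\,d\nu_E$, so we may assume $\psi'(0)=0$. Then
$$\psi(h)=\int_0^h\sinh(h-k)\,(\psi''-\psi)(k)\,dk.$$
For $h\ge0$, (4) gives $|\psi|\le3(hC-S)\le3hS$. The last step is the inequality $he^{-h}\le S$. By parity, $|\psi|\le 3hS$ for all $h$. Hence $N\le(1+3\kappa)J\le3J$. ∎

**Lemma 7.** $N(E\otimes E')\le N(E)+N(E')$.

*Proof.* Write $\nu=\nu_E$ and $\mu=\nu_{E'}$. By (2) and the addition formula for $\sinh$, the functional $J$ is additive. For $\psi\in\mathcal F$ put
$$\psi_\mu(h)=\tfrac12\int[\psi(h+k)+\psi(h-k)]\,d\mu(k).$$
This function is odd. It satisfies (3) because
$$\tfrac12\int[\cosh(h+k)+\cosh(h-k)]\,d\mu(k)=\cosh h.$$
So $\psi_\mu\in\mathcal F$, and likewise $\psi_\nu\in\mathcal F$. Since $\psi(h-k)+\psi(k-h)=0$,
$$\int\psi\,d(\nu*\mu)=\int\psi_\mu\,d\nu+\int\psi_\nu\,d\mu .$$
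Take the supremum over $\psi$. ∎

## 3. Contraction along an edge

### 3.1 A flow that preserves $\mathcal F$

Given $\psi_0\in\mathcal F$, write $\psi_0(h)=Cf_0(m)$. For $t\ge0$ define
$$\psi_t(h)=Cf_t(m),\qquad f_t(m)=e^{2t}f_0(e^{-t}m)+m^2\big(\operatorname{artanh}m-\operatorname{artanh}(e^{-t}m)\big).$$
This is smooth in $(t,h)$ and odd in $h$. Differentiation gives $\partial_tf=2f-m\,\partial_mf+m^3/(1-m^2)$. Equivalently,
$$\partial_t\psi=(2+S^2)\psi-SC\psi'+S^3. \tag{5}$$

**Lemma 8.** *For every $t\ge0$ we have $\psi_t\in\mathcal F$. Moreover, for $h>0$,*
$$6-\frac{\psi_t''-\psi_t}{S}\ \ge\ 4(1-e^{-3t})\frac{m^2}{C^2}. \tag{6}$$

*Proof.* Put $u=\psi''-\psi$ and $w=u'$. We have
$$(S^2\psi-SC\psi')''=(2+4S^2)\psi-(2+3S^2)\psi''-SC\psi''',\qquad (S^3)''=6S+9S^3 .$$
Apply $\partial_h^2-1$ to (5), and then differentiate once more in $h$. This gives
$$\partial_tu+SCu'=6S+8S^3-3S^2u,$$
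$$\partial_tw+SCw'=6C+24S^2C-(1+5S^2)w-6SCu .$$

Fix $t$ and $h>0$. For $0\le s\le t$ define $h(s)>0$ by $\tanh h(s)=e^{s-t}\tanh h$. Along this curve $\dot h=SC$, so $\dot S=SC^2$ and $\dot C=S^2C$. Let $U=u/S$ and $W=w/C$, evaluated at time $s$ and position $h(s)$. Then
$$\dot U=6-U+4S^2(2-U),\qquad \dot W=6-W+6S^2(4-W-U).$$
We rewrite these equations as
$$\begin{aligned}
\tfrac d{ds}(6-U)&=-(1+4S^2)(6-U)+16S^2,\\
\tfrac d{ds}(U+2)&=-(1+4S^2)(U+2)+8+16S^2,\\
\tfrac d{ds}(6-W)&=-(1+6S^2)(6-W)+6S^2(U+2),\\
\tfrac d{ds}(W+2)&=-(1+6S^2)(W+2)+8+6S^2(6-U).
\end{aligned}$$
By (3) and (4), all four quantities are nonnegative at $s=0$. The first two equations show that $6-U$ and $U+2$ stay nonnegative. The last two then show the same for $6-W$ and $W+2$. Since $w$ is even and continuous, $\psi_t\in\mathcal F$.

For (6), note that $e^{s-t}m\le\sinh h(s)\le S$, where $m$ and $S$ are now evaluated at the endpoint $h$. The first of the four equations gives
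$$6-U(t)\ge16m^2\int_0^te^{-(3+4S^2)r}\,dr\ge\frac{16m^2(1-e^{-3t})}{3+4S^2}.$$
Finally, $3+4S^2\le4C^2$. ∎

### 3.2 The contraction inequality

**Proposition 9.** *Let $0<\lambda<1$. There is $c_0=c_0(p,\lambda)>0$ such that every positive experiment satisfies*
$$N(E^\lambda)\le\lambda^2\big(N(E)-c_0\Delta(E)^6\big). \tag{7}$$
*If $N(E)>0$, then with $\gamma=(1-3\kappa^2)/27$ we also have*
$$\frac{\lambda^2}{N(E^\lambda)}\ge\frac1{N(E)}+\gamma(1-\lambda^2). \tag{8}$$

*Proof.* Write $\lambda=e^{-t}$, $E_\tau=E^{e^{-\tau}}$ and $\nu_\tau=\nu_{E_\tau}$. For each outcome, the probabilities in $E_\tau$ satisfy $\dot a=q(b-a)$ and $\dot b=p(a-b)$. Hence $\dot a/a=-2qe^{-h}S$ and $\dot b/b=2pe^hS$, so
$$\dot h=-S(C-\kappa S),\qquad \frac d{d\tau}\log\sqrt{ab}=S(S-\kappa C).$$
For smooth $\varphi$ it follows that
$$\frac d{d\tau}\int\varphi\,d\nu_\tau=\int\mathcal A\varphi\,d\nu_\tau,\qquad \mathcal A\varphi=S(S-\kappa C)\varphi-S(C-\kappa S)\varphi'.$$
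Direct substitution gives
$$(\mathcal A+2)(hS)=-S(SC-h)+\kappa S^3,$$
$$(\mathcal A+2)\psi=(2+S^2)\psi-SC\psi'+\kappa S(S\psi'-C\psi).$$

Fix $\psi_0\in\mathcal F$ and put $\varphi_s=hS+\kappa\psi_s$. By (5),
$$(\mathcal A+2-\partial_s)\varphi_s=-G_s,\qquad G_s=S\big[(SC-h)-\kappa^2(S\psi_s'-C\psi_s)\big]. \tag{9}$$
The function $G_s$ is even, and the bracket vanishes at $0$. For $h>0$ the derivative of the bracket is
$$2S^2-\kappa^2S(\psi_s''-\psi_s)=2(1-3\kappa^2)S^2+\kappa^2S^2\Big(6-\frac{\psi_s''-\psi_s}S\Big).$$
This is where the condition $pq\ge1/6$ enters.

By (6), this derivative is at least $2(1-3\kappa^2)h^2+4\kappa^2(1-e^{-3s})m^4$. Integrate, using $h\ge m$ and $\int_0^h\tanh^4k\,dk\ge m^5/5$. For all $h$ we obtain
$$G_s\ge\tfrac23(1-3\kappa^2)\,C(hm)^2+\tfrac45\kappa^2(1-e^{-3s})\,Cm^6 .$$
Jensen's inequality for the probability measure $C\,d\nu_\tau$ now gives
$$\int G_{t-\tau}\,d\nu_\tau\ge g(\tau):=\tfrac23(1-3\kappa^2)J(E_\tau)^2+\tfrac45\kappa^2(1-e^{-3(t-\tau)})\Delta(E_\tau)^6 .$$

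By (9), the derivative of $e^{2\tau}\int\varphi_{t-\tau}\,d\nu_\tau$ is at most $-e^{2\tau}g(\tau)$. Its value at $\tau=0$ is at most $N(E)$, because $\psi_t\in\mathcal F$. Integrating over $[0,t]$ and taking the supremum over $\psi_0$ yields
$$e^{2t}N(E_t)\le N(E)-\int_0^te^{2\tau}g(\tau)\,d\tau. \tag{10}$$
We have $J(E_\tau)^2\ge\Delta(E_\tau)^6=e^{-6\tau}\Delta(E)^6$, and at least one of $1-3\kappa^2$ and $\kappa^2$ is positive. This proves (7).

For (8), let $n(t)=e^{2t}N(E_t)$, which is positive. Apply (10) starting from $E_s$, and use $J\ge N/3$. For $s<t$ this gives
$$n(t)\le n(s)-2\gamma\int_s^te^{-2\tau}n(\tau)^2\,d\tau .$$
So $1/n$ is nondecreasing, and its derivative is at least $2\gamma e^{-2t}$ almost everywhere. Therefore $1/n(t)\ge1/n(0)+\gamma(1-e^{-2t})$, which is (8). ∎

## 4. Proofs of Theorems 1(a) and 2

If $E=(a,b)$ is the experiment that observes level $n$, then $X_n=pq\sum_\omega(a_\omega-b_\omega)^2/c_\omega$. The Cauchy–Schwarz inequality and the bound $c\ge p(a+b)$ give
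$$4pq\,\Delta_n^2\le X_n\le\sum_\omega\frac{(a_\omega-b_\omega)^2}{a_\omega+b_\omega}\le2\min\{\Delta_n,J(E)\}. \tag{11}$$
Thus reconstruction is equivalent to $X_n\not\to0$.

**The lower bound in Theorem 2.** We use the linear estimator of [EKPS]. The argument is valid for every $p$.

Let $\theta$ be the unit current flow from $\rho$ to level $n$, and put $Z=\sum_{|v|=n}\theta(v)\xi(\sigma_v)/\Lambda_v$. The function $\xi$ is an eigenfunction of every edge channel. Hence $\mathbb E[Z\xi(\sigma_\rho)]=1$ and
$$\mathbb EZ^2=\sum_{v,w}\theta(v)\theta(w)\Lambda_{v\wedge w}^{-2}=1+R_n .$$
The last equality holds because $\Lambda_v^{-2}-1$ is the sum of the resistances from $\rho$ to $v$. By Cauchy–Schwarz, $X_n\ge1/(1+R_n)$.

**The upper bound in Theorem 2.** For a vertex $v$, let $E_v$ be the experiment on $\sigma_v$ that observes its level-$n$ descendants. Let $R_v$ be the corresponding effective resistance, computed with $v$ as the root. We show by induction from the leaves that $\gamma N(E_v)\le1/R_v$ for $|v|<n$. Branches that do not reach level $n$ can be deleted.

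Let $w$ be a child of $v$, joined to it by an edge with parameter $\lambda$. The branch through $w$ has resistance $(1-\lambda^2+R_w)/\lambda^2$. If $|w|<n$, then (8) and the induction hypothesis give
$$\gamma N(E_w^\lambda)\le\frac{\lambda^2}{1-\lambda^2+R_w}.$$
If $|w|=n$, the same bound holds with $R_w=0$. To see this, apply (8) to $I^\mu$ with parameter $\lambda/\mu$ and let $\mu\uparrow1$.

Conductances in parallel add, so Lemma 7 completes the induction. Now (11) gives
$$X_n\le2N(E_\rho)\le\frac2{\gamma R_n}=\frac{27}{(6pq-1)R_n}.\qquad∎$$

**Proof of Theorem 1(a).** We use two results of Lyons [L]. The network with resistance $b^{|v|}$ on the edge entering $v$ is transient if $b<\operatorname{br}(T)$. A supercritical Galton–Watson tree has $\operatorname{br}(T)=d$ almost surely on survival. With the lower bound above, these give both reconstruction statements.

Put $N_*=N(I^\lambda)<\infty$. Suppose $\operatorname{br}(T)\lambda^2<1$. By the definition of the branching number, there are finite minimal cutsets $\Pi$ with $\sum_{v\in\Pi}\lambda^{2|v|}$ arbitrarily small. Let $E_\Pi$ be the experiment that observes the spins on $\Pi$. Lemma 7 and (7) give
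$$\Delta(E_\Pi)^2\le N(E_\Pi)\le N_*\sum_{v\in\Pi}\lambda^{2(|v|-1)} .$$
For large $n$, the Markov property gives $\Delta_n\le\Delta(E_\Pi)$. Hence $\Delta_n\to0$.

Finally, take a Galton–Watson tree with $d\lambda^2\le1$. Let $N_n$ be the expectation, over the tree, of the potential of the level-$n$ experiment. Then $N_1\le dN_*$. By Lemma 7 and (7),
$$0\le N_{n+1}\le d\lambda^2\big(N_n-c_0\,\mathbb E\Delta_n^6\big)\le N_n-c_0\,\mathbb E\Delta_n^6 .$$
So $\sum_n\mathbb E\Delta_n^6<\infty$, and $\mathbb E\Delta_n\to0$. ∎

## 5. Proof of Theorem 3

Reconstruction for $d\lambda^2>1$ follows as in Section 4, since the linear estimator works for either sign of $\lambda$. The case $\lambda=0$ is trivial. So assume $0<d\lambda^2\le1$.

Let $r=p/q\in[1/2,1]$, and write $D$ for the Kullback–Leibler divergence. The functional
$$F(E)=(2-r)D(a\|b)+(2r-1)D(b\|a)$$
is nonnegative and additive under products.

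For a positive experiment, define $y\in(-r,1)$ by $a/c=1+y/r$ and $b/c=1-y$. Under the law $c$ we have $\mathbb Ey=0$ and $\mathbb E|y|=2p\Delta(E)$. An edge replaces $y$ by $\lambda y$.

We can write $F(E)=\mathbb Ef(y)$ with $f(0)=f'(0)=0$. Differentiating twice shows that $f''$ is a positive constant times
$$\Gamma(y)=\frac1{1+r}\left[\frac{2-r}{(1+y/r)(1-y)^2}+\frac{2r-1}{(1+y/r)^2(1-y)}\right]=\frac{r\,(r+2(1-r)y)}{(r+y)^2(1-y)^2}.$$
The first expression is a nonnegative combination of strictly log-convex functions, so $\Gamma$ is strictly convex. The second gives
$$\Gamma(y)-\Gamma(-ry)=\frac{(1-r^2)\,y^2\,\big[4r-1-r^2+2(1-r+r^2)y\big]}{(r+y)^2(1-y)^2(1+ry)^2}.$$
The bracket is strictly increasing in $y$. At $y=-r$ it equals $(2r-1)(1-r^2)\ge0$.

It follows that $\Gamma(\lambda y)<\Gamma(y)$ for $y\ne0$. For $\lambda=-r>-1$ this is the last display. For $-r<\lambda<1$ it follows from that display and strict convexity. Therefore $g(y)=f(y)-\lambda^{-2}f(\lambda y)$ is strictly convex, with minimum $g(0)=0$, and
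$$F(E^\lambda)=\lambda^2\big(F(E)-\mathbb Eg(y)\big). \tag{12}$$

We check that the level-2 experiment is positive and has finite expected $F$. This is clear if $\lambda>-r$, since then all entries of $M$ are positive. If $\lambda=-r$, an edge maps $(a,b)$ to $(a',b')=(b,\,ra+(1-r)b)$. Then
$$D(a'\|b')\le-\log(1-r),\qquad D(b'\|a')\le rD(a\|b).$$
So both divergences have finite expectation after two levels.

As in Section 4, (12) now gives $\sum_{n\ge2}\mathbb Eg(y_n)<\infty$, where $y_n$ belongs to the level-$n$ experiment and we also average over the tree. Hence $y_n\to0$ in probability, and $\mathbb E\Delta_n\to0$.

The hard-core channel has $\lambda=-r$ with $r\in(0,1)$. Its fugacity is $r/(1-r)^{d+1}$, which increases with $r$. For $r\ge1/2$, we have shown that reconstruction holds exactly when $r>d^{-1/2}$.

For $r<1/2$, convexity in $r$ and the case $r=1/2$ of (12) give
$$D\big(b\,\|\,ra+(1-r)b\big)\le2r\,D\big(b\,\|\,\tfrac{a+b}2\big)\le\tfrac r2D(a\|b).$$
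If $d\le4$ then $dr/2<1$, so there is no reconstruction. Substituting $r=d^{-1/2}$ into the fugacity gives the three stated values. ∎

## 6. Proof of Theorem 5

We expand around the uninformative experiment, following the approach of Sly [S]. The quadratic term for general channels was computed non-rigorously in [RSZ]. We use that this term is a gradient, which lets us build an invariant set of informative experiments.

### 6.1 Moment expansions

Let $H$ be the space of mean-zero functions in $L^2(\pi)$, with norm $|\cdot|$. An experiment is now a family $(P_i)_{i\in\Omega}$ of laws on a countable set. Draw an outcome from $\bar P=\sum_i\pi_iP_i$, and put $x(i)=P_i/\bar P-1$. Then $x$ is a centered random vector in the compact set $\{x\in H:x\ge-1\}$. Write
$$\Sigma(x)=\mathbb E\,x\otimes x,\qquad m_k(x)=\mathbb E|x|^k .$$
We identify symmetric operators on $H$ with their kernels, and use the Hilbert–Schmidt norm $\|\cdot\|$. We extend $\Phi$ to all of them by $\Phi(A)=\sum_{i,j}\pi_i\pi_jA(i,j)^3-2\operatorname{tr}A^3$.

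An edge sends $x$ to $Mx$. To form a product, take independent $x$ and $z$, weight their joint law by $1+t$ where $t=\langle x,z\rangle$, and set
$$x\star z=\frac{v}{1+t},\qquad v=x+z+(xz-t).$$
Here $xz$ is the pointwise product. Pointwise in $(x,z)$,
$$(1+t)(x\star z)^{\otimes2}=(1-t)v^{\otimes2}+O\big(t^2(|x|^2+|z|^2)\big),$$
$$(1+t)|x\star z|^4=(1-3t)|v|^4+O(t^2).$$
For $t\ge-1/2$ these are Taylor expansions. For $t<-1/2$ they hold because all terms are bounded and $|x||z|>1/2$.

On the right-hand sides, terms of degree one in $x$ or in $z$ have mean zero. Therefore
$$\Sigma(x\star z)=\Sigma(x)+\Sigma(z)+B\big(\Sigma(x),\Sigma(z)\big)+O\big(m_3(x)m_2(z)+m_2(x)m_3(z)\big), \tag{13}$$
$$m_4(x\star z)=m_4(x)+m_4(z)+O\big(m_2(x)m_2(z)\big). \tag{14}$$
The bilinear map $B$ is the expectation of $(xz-t)^{\otimes2}-t(x\otimes z+z\otimes x)$. So $B(A,A)$ is the kernel $A(i,j)^2$ compressed to $H$, minus $2A^2$. That is,
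$$B(A,A)=\tfrac13\nabla\Phi(A).$$

Mutual information is subadditive under products and comparable to $m_2$, with constants depending on $\pi$. Hence $m_2(z^{\star j})=O(j\,m_2(z))$.

Put $\delta=m_4(z)^{1/2}$. By (14),
$$m_4(z^{\star j})\le j\,m_4(z)+O\big(j^2m_2(z)^2\big)=O(j^2\delta^2),$$
and so $m_3(z^{\star j})=O((j\delta)^{3/2})$. Using only $m_3=O(m_2)$, (13) gives $\Sigma(z^{\star j})=j\Sigma(z)+O(j^2\delta^2)$. Inserting both bounds into (13) and summing over $j<k$ gives
$$\Sigma(z^{\star k})=k\Sigma(z)+\tfrac13\tbinom k2\nabla\Phi(\Sigma(z))+O(k^3\delta^{5/2}).$$

Now take $z=Mx$ and average over the observed offspring number $k$. Let $x'$ denote the result of this one generation. With $\Sigma=\Sigma(x)$ and $\beta=\mathbb E[k(k-1)]/(6d^2)>0$, we get
$$\Sigma(x')=dM\Sigma M+\beta\nabla\Phi(dM\Sigma M)+O\big(m_4(x)^{5/4}\big), \tag{15}$$
$$m_4(x')\le d^{-1}m_4(x)+K_0\,m_2(x)^2 \tag{16}$$
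for a constant $K_0$.

### 6.2 An invariant set

Let $V\subset H$ be the span of the eigenfunctions with eigenvalues $\pm\lambda$, and let $\Sigma_V$ be the compression of $\Sigma$ to $V$. On $V$, the operator $\Theta=M/\lambda$ is an orthogonal involution. The map $\Sigma\mapsto dM\Sigma M$ sends $\Sigma_V$ to $\Theta\Sigma_V\Theta$. It contracts $\Sigma-\Sigma_V$ by a fixed factor $\vartheta<1$.

For symmetric operators $A$ on $V$, define the cubic form
$$\Psi(A)=\beta\big(\Phi(A)+\Phi(\Theta A\Theta)\big).$$
Normalize $\|Q\|=1$. Since $\Theta Q\Theta=Q$, we have $\Psi(Q)>0$. By Sard's theorem, choose $\eta\in(0,\Psi(Q))$ that is a regular value of $\Psi$ on the unit sphere. By compactness, there is $\zeta>0$ such that the spherical gradient satisfies $\|\nabla_{\rm s}\Psi\|^2\ge\zeta$ wherever $\eta\le\Psi\le\eta+\zeta$.

Choose $K\ge|\Omega|$ with $K/d+4K_0|\Omega|\le K-1$. For small $\varepsilon>0$, let $\mathcal K$ be the set of experiments with
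$$\|\Sigma_V\|=\varepsilon,\qquad\Psi(\Sigma_V/\varepsilon)\ge\eta,\qquad\|\Sigma-\Sigma_V\|\le\varepsilon^{3/2},\qquad m_4\le K\varepsilon^2 .$$
This set is nonempty. If $Q$ has $L$ terms, take $x=\pm\sqrt{\varepsilon Lc_\ell}\,\xi_\ell$ with a uniform sign and a uniform index $\ell$.

Let $x\in\mathcal K$, write $\Sigma_V=\varepsilon A$, and let $x''$ be the result of two generations. For small $\varepsilon$, both $\Sigma(x)$ and $\Sigma(x')$ have norm at most $2\varepsilon$. So both experiments have $m_2^2\le4|\Omega|\varepsilon^2$. Applying (15) and (16) twice gives
$$\begin{gathered}
m_4(x'')\le(K-1)\varepsilon^2,\qquad \|\Sigma''-\Sigma''_V\|\le\vartheta^2\varepsilon^{3/2}+O(\varepsilon^2),\\
\Sigma''_V=\varepsilon A+\varepsilon^2\nabla\Psi(A)+O(\varepsilon^{5/2}).
\end{gathered}\tag{17}$$

Now replace $M$ by any channel $M'$ whose entries are within $\varepsilon^3$ of those of $M$. We keep $\pi$ as the reference prior. By coupling the two generations, each law $P_i$ changes by $O(\varepsilon^3)$ in total variation. The moments above are Lipschitz in these laws. So the estimates (17) persist, with an extra error $O(\varepsilon^3)$.

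Euler's identity $\langle A,\nabla\Psi(A)\rangle=3\Psi(A)$ then gives, for small $\varepsilon$,
$$\|\Sigma''_V\|=\varepsilon+3\varepsilon^2\Psi(A)+O(\varepsilon^{5/2})>\varepsilon.$$
By the choice of $\zeta$, we also have
$$\Psi\big(\Sigma''_V/\|\Sigma''_V\|\big)=\Psi(A)+\varepsilon\|\nabla_{\rm s}\Psi(A)\|^2+O(\varepsilon^{3/2})\ge\eta .$$

Erasing the observation with some probability multiplies all moments by a common factor less than one. Choose this probability so that $\|\Sigma_V\|$ returns to $\varepsilon$. The resulting experiment lies in $\mathcal K$.

By iteration, for every $n$ some randomized function of the tree and its level-$2n$ spins is an experiment in $\mathcal K$. Such an experiment has $m_2\ge\varepsilon$, so $\mathbb E\Delta_{2n}$ is bounded below. Reconstruction therefore holds for $M'$.

In particular, it holds for $M'(i,j)=(1-s)M(i,j)+s\pi_j$ with small $s>0$. This channel is strictly below the KS bound. ∎

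### 6.3 Applications

**Proof of Theorem 1(b).** Take $Q=\xi\otimes\xi$. Then
$$\Phi(Q)=(\mathbb E_\pi\xi^3)^2-2=\frac1{pq}-6,$$
which is positive when $pq<1/6$. ∎

**Equal-input models.** Consider the channel (1) on $n$ states with an arbitrary positive law $\pi$. Take $Q(i,j)=\mathbf 1_{i=j}/\pi_i-1$. Then
$$\Phi(Q)=\sum_i\frac1{\pi_i}-5n+4\ \ge\ (n-1)(n-4),$$
with equality only for uniform $\pi$. So the KS bound is not tight for any $\pi$ when $n\ge5$, and for any non-uniform $\pi$ when $n=4$. Together with [O2], this shows that Jukes–Cantor is the only F81 model whose KS bound is tight on regular or Poisson trees.

**The model of [LJN].** There are two classes of $k$ states. The within-class eigenvalue $\lambda_1$ has multiplicity $2(k-1)$, and the between-class eigenvalue is $\lambda_2$. Assume $|\lambda_2|\le|\lambda_1|$. Take $Q(i,j)=2(k\mathbf 1_{i=j}-1)$ within a class and $Q(i,j)=0$ between classes. Then
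$$\Phi(Q)=4(k-1)(k-2)-4(k-1)=4(k-1)(k-3).$$
This recovers the main theorem of [LJN] for $k\ge4$. It also extends that theorem to Galton–Watson trees and to all nearby channels.

## 7. What remains open

For $\lambda<0$ and $p_*\le p<1/3$, the results here do not decide tightness. The large-degree theorem of [LN] applies there when $p>p_*$. In particular, the hard-core model with $5\le d\le13$ remains open. For $d\ge14$ its KS point has $pq<1/6$, so the bound is not tight.

Theorem 5 is only a sufficient condition for non-tightness, and we do not determine the threshold of Kimura's four-state models.
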